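\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,fullpage}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\cN}{\mathcal N}
\newcommand{\cB}{\mathcal B}
\newcommand{\cM}{\mathcal M}
\DeclareMathOperator{\lcm}{lcm}
\DeclareMathOperator{\supp}{supp}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{proposition}[lem]{Proposition}

\title{Inhomogeneous Diophantine approximation\\ along arbitrary sequences of denominators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Khintchine's Theorem can fail when the denominators are restricted to a sequence $q_1<q_2<\cdots$, even if the errors $\psi_n$ decrease. We show that a non-Liouville irrational shift $\gamma$ removes this obstruction. For \emph{every} such sequence and every decreasing $(\psi_n)$ with divergent sum, the inequality $\|q_n\alpha-\gamma\|\le\psi_n$ almost surely has the expected number of solutions, with an error of nearly square-root size. We also find the point among the Liouville numbers at which the behaviour changes. Khintchine's Theorem and the asymptotic formula hold along all sequences if $\limsup_{B\to\infty}(\log\log\|B\gamma\|^{-1})^2/\log B<2$, and both fail along some sequence if this quantity exceeds $2$.
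\end{abstract}

\section{Introduction and statement of results}

\subsection*{Khintchine-type results}

For $\psi:\N\to[0,1/2]$ and $\gamma\in\R$, let
\[
W(\psi,\gamma):=\{\alpha\in\T:\|q\alpha-\gamma\|\le\psi(q)\text{ for infinitely many }q\in\supp\psi\}.
\]
This set is null if $\sum\psi(q)$ converges. By the theorems of Khintchine, Sz\"usz \cite{Szu} and Schmidt \cite{Sch}, it has full measure if the series diverges and $\psi$ is non-increasing. Monotonicity cannot be dropped, as Duffin and Schaeffer \cite{DS} showed for $\gamma=0$ and Ram\'irez \cite{Ram} showed for every $\gamma$. This difficulty belongs to dimension one: after the work of Allen and Ram\'irez \cite{AR}, Hauke \cite{Hau}, Kim \cite{Kim}, and Allen, Hauke-Treuer and Ram\'irez \cite{AHR}, no other case of the inhomogeneous Khintchine--Groshev Theorem needs monotonicity.

The basic non-monotonic problem in dimension one, going back to Cassels \cite{Cas} and LeVeque \cite{LeV}, is to restrict a decreasing function to a set of denominators.

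\medskip
\noindent{\bf Question.} {\it For which $\gamma$ does Khintchine's Theorem hold along every increasing sequence of denominators, that is, for every $\psi$ which is non-increasing on its support?}
\medskip

Chow, Hauke, Pollington and Ram\'irez \cite{CHPR} proved that it fails for all rational $\gamma$, including $\gamma=0$. They also proved that it fails whenever $\|B\gamma\|^{-1}\ge\exp\exp\exp(B^{7000})$ infinitely often. Hesseling and Ram\'irez \cite[Problem 1.5]{HR} asked whether their counterexamples, which have prescribed shifts, can be made monotonic on their support.

In the positive direction, Yu \cite{Yu} obtained full measure from divergence for a class of shifts containing the non-Liouville irrationals, provided that $\psi(q)\ll q^{-1}(\log\log q)^{-2}$. The weak inhomogeneous Duffin--Schaeffer conjecture, proved in \cite{BHV} for rational shifts and in the preprint \cite{OAI} for all shifts, gives full measure when $\sum\varphi(q)\psi(q)/q=\infty$. This does not decide the Question, because $\varphi(q)/q$ can tend to zero arbitrarily fast along a sequence. To our knowledge, no shift was known for which the answer is positive.

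We answer the Question apart from one boundary case. For irrational $\gamma$ put
\[
\kappa(\gamma):=\limsup_{B\to\infty}\frac{\big(\log\log\|B\gamma\|^{-1}\big)^2}{\log B},
\]
and put $\kappa(\gamma):=\infty$ for rational $\gamma$.

\begin{thm}\label{thm1}
Let $\gamma\in\R$.
\begin{itemize}
\item[(i)] Suppose $\kappa(\gamma)<2$. For all positive integers $q_1<q_2<\cdots$ and all reals $\psi_1\ge\psi_2\ge\cdots\ge0$,
\[
\lambda\big(\{\alpha\in\T:\|q_n\alpha-\gamma\|\le\psi_n\text{ for infinitely many }n\}\big)=
\begin{cases}0&\text{if }\sum\psi_n<\infty,\\ 1&\text{if }\sum\psi_n=\infty.\end{cases}
\]
\item[(ii)] Suppose $\kappa(\gamma)>2$. Then there are such sequences with $\sum\psi_n=\infty$ for which this set is null.
\end{itemize}
\end{thm}

The transition thus takes place near $\|B\gamma\|=\exp(-\exp\sqrt{2\log B})$. Every non-Liouville irrational, for instance $\sqrt2$, $e$ or $\pi$, has $\kappa(\gamma)=0$. For these shifts there is no counterexample that decreases on its support.

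\subsection*{The quantitative theory}

Write
\[
\cN(\alpha,Q):=\#\{q\in\supp\psi:\ q\le Q,\ \|q\alpha-\gamma\|\le\psi(q)\},\qquad \Psi(Q):=2\sum_{q\le Q}\psi(q).
\]
Asymptotic formulae for $\cN(\alpha,Q)$ are classical for special supports, such as the values of a polynomial \cite{Sch}. For general supports, the classical error terms contain divisor or GCD sums and can exceed the main term; see \cite{Har,Spr}. Hauke \cite{Hau} found that for a linear form in two variables and polynomially decaying $\psi$, a non-Liouville shift eliminates these sums. We show that the same happens in one variable, along any sequence and with no rate of decay.

Much less than monotonicity is needed. Call $\psi:\N\to[0,1/2]$ \emph{$K$-regular} if each of the level sets
\[
\{q\in\N:2^{-k-1}<\psi(q)/q\le2^{-k}\},\qquad k\in\N,
\]
meets at most $K$ of the intervals $[2^i,2^{i+1})$. Suppose that $\psi(q)/q^\theta$ is non-increasing on $\supp\psi$ for some $\theta<1$. Then two elements of a level set have ratio below $2^{1/(1-\theta)}$, so $\psi$ is $K$-regular with $K$ depending only on $\theta$.

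\begin{thm}\label{thm2}
Let $\psi:\N\to[0,1/2]$ be $K$-regular for some $K$, with $\sum\psi(q)=\infty$.
\begin{itemize}
\item[(i)] If $\kappa(\gamma)<2$, then $\cN(\alpha,Q)\sim\Psi(Q)$ as $Q\to\infty$, for almost every $\alpha$.
\item[(ii)] If $\gamma$ is a non-Liouville irrational, then for every $\varepsilon>0$ and almost every $\alpha$,
\[
\cN(\alpha,Q)=\Psi(Q)+O\big(\Psi(Q)^{1/2+\varepsilon}\big),\qquad Q\to\infty.
\]
\end{itemize}
\end{thm}

\subsection*{Remarks on the theorems and further research}

\begin{itemize}
\item The range $\theta<1$ is sharp. For every $\gamma$ there is a counterexample in which $\psi(q)/q$ is non-increasing on the support. We recall it at the end of the article, where we also deduce versions of our results for Hausdorff measures and for linear forms.

\item Theorem \ref{thm2} also applies to parts of an arbitrary $\psi:\N\to[0,1/2]$. Keeping one dyadic piece of each level set, we see that for $\kappa(\gamma)<2$ the set $W(\psi,\gamma)$ has full measure as soon as
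\[
\sum_{k\ge1}\ \max_{i\ge0}\sum_{\substack{2^i\le q<2^{i+1}\\ 2^{-k-1}<\psi(q)/q\le2^{-k}}}\psi(q)=\infty.
\]
So every counterexample for such a shift keeps $\psi(q)/q$ nearly constant over an unbounded number of scales of $q$, as the example in \cite{DS} does.

\item We leave open the case $\kappa(\gamma)=2$, and whether $\Psi(Q)^\varepsilon$ can be replaced by a power of $\log\Psi(Q)$. Unlike the examples in \cite{CHPR}, those in Theorem \ref{thm1}(ii) are not restrictions of a function prescribed in advance.

\item We count all solutions. For the failure of the coprime inhomogeneous Duffin--Schaeffer conjecture, see \cite{HMP,HL}. Rates of approximation valid for every sequence of denominators are studied by Hauke-Treuer and Munsch \cite{HM}.
\end{itemize}

Here is an outline of the argument. Let $r/q=a/b$ in lowest terms, and let $D$ be the size of $a\psi(q)+b\psi(r)$. The events attached to $q$ and $r$ are nearly independent unless $D$ is small. As in \cite{Hau}, they are disjoint unless $\|(a-b)\gamma\|\ll D$. We must show that such pairs are rare in an arbitrary set of integers, and we cannot afford to lose a logarithm. To do so we prove that a bilinear form with an arbitrary kernel in $(a,b)$ is controlled by configurations $q=Ns/t$, $r=Ns'/t'$. On these, $(a-b)\gamma$ is a bilinear phase.

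This step builds on the concentration argument which Green and Walker \cite{GW} extracted from the work of Koukoulopoulos and Maynard \cite{KM}, and which Hauke, Vazquez and Walker \cite{HVW} developed further. The preprint \cite{OAI} also combines that argument with equidistribution of the shift, in a setting weighted by $\varphi(q)/q$.

For non-Liouville shifts nothing more is needed. If $\gamma$ is extremely close to $h/B$, some pairs with $a\equiv b\pmod B$ remain. Their arcs are close to common fractions $(Bn+h)/(Bq)$; numerators of this form are also used in \cite{CT,BHV}. The constant $2$ then has the following heuristic explanation. Put $X=\|B\gamma\|^{-1}$ and $L=\log\log X$. A typical numerator has about one prime factor $\ell$ for each unit interval of $\log\log\ell$ in $[0,L]$. Within a set of $X^{O(1)}$ denominators, $\ell$ can be exchanged for at most about $\log X/\log\ell$ other primes. This gives about $\exp(L^2/2)$ exchanges in all, and a proportion $1/B$ of them respects the congruence. The balance is at $L^2=2\log B$.

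\section{Notation and Preliminary results}

\subsection*{Notation}

We write $\lambda$ for Lebesgue measure on $\T=\R/\Z$, $\|x\|$ for the distance from $x$ to $\Z$, and $e(x)=e^{2\pi ix}$. The letter $\ell$ always denotes a prime, $v_\ell$ is the $\ell$-adic valuation, and $\tau$ is the divisor function. For $1<p<2$ we put $p'=p/(p-1)$, and $\|f\|_p$ is the norm with respect to counting measure. An irrational $\gamma$ is non-Liouville if $\|n\gamma\|\gg n^{-w}$ for some $w$ and all $n\in\N$.

For a pair $q,r\in\N$ we always write
\[
a=r/\gcd(q,r),\qquad b=q/\gcd(q,r).
\]

\subsection*{Preliminaries}

For $q\in\supp\psi$ let $A_q:=\{\alpha\in\T:\|q\alpha-\gamma\|\le\psi(q)\}$. This set has measure $2\psi(q)$. It is the union of the arcs $I_{q,n}$, $n\bmod q$, with centre $(n+\gamma)/q$ and radius $\psi(q)/q$, and these arcs have disjoint interiors. For finite $S\subset\supp\psi$ put
\[
\cN_S:=\sum_{q\in S}\mathbf 1_{A_q},\qquad \Psi_S:=\sum_{q\in S}\lambda(A_q).
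\]
The theorems follow from the next two lemmas, which are proved in Sections \ref{sec3} and \ref{sec4}.

\begin{lem}\label{key}
Let $\psi$ be $K$-regular and let $S\subset\supp\psi$ be finite.
\begin{itemize}
\item[(i)] If $\kappa(\gamma)<2$ and $\Psi_S\ge2$, then $\int|\cN_S-\Psi_S|\,d\lambda\ll_{\gamma,K}\Psi_S(\log\Psi_S)^{-4}$.
\item[(ii)] If $\gamma$ is a non-Liouville irrational and $\varepsilon>0$, then $\int(\cN_S-\Psi_S)^2\,d\lambda\ll_{\gamma,K,\varepsilon}\Psi_S+\Psi_S^{1+\varepsilon}$.
\end{itemize}
\end{lem}

\begin{lem}\label{block}
Let $\kappa(\gamma)>2$ and $\varepsilon>0$. There are arbitrarily small $\psi_0>0$ for which some finite $S\subset\N$ satisfies
\[
\psi_0|S|\ge1,\qquad \lambda\Big(\bigcup_{q\in S}\{\alpha:\|q\alpha-\gamma\|\le\psi_0\}\Big)\le\varepsilon.
\]
\end{lem}

\begin{proof}[Proof of Theorem \ref{thm2}, assuming Lemma \ref{key}]
(i) Let $Q_k$ be minimal with $\Psi(Q_k)\ge e^{\sqrt k}$. Then
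\[
\int\big|\cN(\alpha,Q_k)/\Psi(Q_k)-1\big|\,d\alpha\ll k^{-2}.
\]
This is summable, so $\cN(\alpha,Q_k)\sim\Psi(Q_k)$ almost everywhere. Both sides are monotonic in $Q$, and $\Psi(Q_{k+1})\sim\Psi(Q_k)$, so the claim follows.

(ii) Let $Q_0=0$ and let $Q_k$ be minimal with $\Psi(Q_k)\ge k$, so that $\Psi(Q_k)<k+1$. The functions $E_k=\cN(\cdot,Q_k)-\Psi(Q_k)$ satisfy $\int(E_n-E_m)^2\ll(n-m)^{1+\varepsilon}$ for $m<n$. Each interval $(0,n]$ with $n\le2^J$ is a disjoint union of at most $J+1$ dyadic intervals. By Cauchy--Schwarz,
\[
\int\max_{n\le2^J}E_n^2\,d\lambda\ll J\sum_{0\le j\le J}2^{J-j}2^{j(1+\varepsilon)}\ll J2^{J(1+\varepsilon)}.
\]
Markov's inequality and the Borel--Cantelli Lemma give $E_n=O(n^{1/2+\varepsilon})$ almost everywhere. Monotonicity extends the estimate to all $Q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}, assuming Theorem \ref{thm2} and Lemma \ref{block}]
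The convergence case of (i) is the Borel--Cantelli Lemma. In the divergence case, apply Theorem \ref{thm2}(i) with $\psi(q_n)=\min\{\psi_n,1/2\}$ and $\psi=0$ elsewhere.

For (ii), apply Lemma \ref{block} with $\varepsilon=2^{-k}$, $k\in\N$, and with decreasing values of $\psi_0$. Call the resulting sets $S_k$. Multiplying $S_k$ by a positive integer does not change the measure of the union, so we may arrange that $\max S_k<\min S_{k+1}$. Let $(q_n)$ enumerate $\bigcup_kS_k$, and let $\psi_n$ be the value of $\psi_0$ for the block containing $q_n$. Then $\sum\psi_n=\infty$, and the limsup set is null by the Borel--Cantelli Lemma applied to the blocks.
\end{proof}

\section{Proof of Lemma \ref{key}}\label{sec3}

\subsection*{Counting pairs with prescribed ratios}

Fix $1<p<2$. In this subsection $f,g:\N\to[0,\infty)$ and $\Phi:\N^2\to[0,\infty)$ are finitely supported, and
\[
\Lambda_\Phi(f,g):=\sum_{q,r}f(q)g(r)\Phi(a,b).
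\]
We prove two bounds for this form. Both come from the following variant of \cite[Lemma 2.1]{GW}.

\begin{lem}\label{local}
Let $(x_i)_{i\in\Z}$ and $(y_i)_{i\in\Z}$ be non-negative and finitely supported, with $\|x\|_p=\|y\|_p=1$. Let $n$ maximize $x_ny_n$, and put $\xi=1-x_ny_n$ and $z_j=\sum_ix_iy_{i+j}$. Then
\[
z_0\le1-(1-p/2)\xi,\qquad z_j\le2(2\xi)^{1/p}\quad(j\ne0),\qquad
\sum_{\substack{i\ne n\\ i+j\ne n}}x_iy_{i+j}\le(2\xi)^{2/p}\quad(j\in\Z).
\]
\end{lem}

\begin{proof}
By Cauchy--Schwarz, $z_0\le(1-\xi)^{1-p/2}\sum_i(x_iy_i)^{p/2}\le(1-\xi)^{1-p/2}$. This gives the first bound. Since $x_n\ge1-\xi$, we have $\sum_{i\ne n}x_i^p\le2\xi$, and hence $(\sum_{i\ne n}x_i^2)^{1/2}\le(2\xi)^{1/p}$. The same holds for $y$, and Cauchy--Schwarz gives the third bound. For $j\ne0$, the term $i=n$ of $z_j$ is at most $y_{n+j}\le(2\xi)^{1/p}$. The other terms contribute at most $(2\xi)^{1/p}\|y\|_2\le(2\xi)^{1/p}$.
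\end{proof}

The first bound is useful for very sparse kernels. For the kernel $(ab)^{-s}$, a similar tensor product argument appears in \cite[Section 2]{OAI}.

\begin{lem}\label{tensor}
There is a constant $C_p$ such that
\[
\Lambda_\Phi(f,g)\le\|f\|_p\|g\|_p\Big(\sum_{a,b}\Phi(a,b)^{p'}\tau(ab)^{C_p}\Big)^{1/p'}.
\]
\end{lem}

\begin{proof}
Choose $C$ with $8\sum_{j\ne0}(1+|j|)^{-C}\le1-p/2$. In Lemma \ref{local} we have $z_0^p\le z_0$, and $z_j^p\le8\xi$ for $j\neq0$. Hence $\sum_j(1+|j|)^{-C}z_j^p\le1$. With $C_p=Cp'/p$, H\"older's inequality and homogeneity give
\[
\sum_{i,j\in\Z}x_iy_{i+j}w_j\le\|x\|_p\|y\|_p\Big(\sum_jw_j^{p'}(1+|j|)^{C_p}\Big)^{1/p'}
\]
for all non-negative, finitely supported $x,y,w$. Apply this to one coordinate at a time, keeping the other coordinates fixed. We obtain the same inequality on $\Z^d$, with weight $\prod_{\nu\le d}(1+|j_\nu|)^{C_p}$. Now identify positive rationals with their vectors of valuations. The weight of the reduced fraction $a/b$ is $\tau(ab)^{C_p}$.
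\end{proof}

The divisor function in Lemma \ref{tensor} costs a power of a logarithm. The second bound avoids this loss. Let $\|\Phi\|_*$ be the least constant such that
\[
\sum_{s,t,s',t'\in\N}F(s,t)G(s',t')\Phi(s't,st')\le\|\Phi\|_*\|F\|_p\|G\|_p
\]
for all $F,G\ge0$. For $u,v\in\N$ write $\Phi_{u,v}(a,b)=\Phi(ua,vb)$.

\begin{lem}\label{transfer}
Let $\sigma>(p-1)/2$ and put $\cM(\Phi):=\sup_{u,v\in\N}(uv)^\sigma\|\Phi_{u,v}\|_*$. Then
\[
\Lambda_\Phi(f,g)\ll_{p,\sigma}\cM(\Phi)\|f\|_p\|g\|_p.
\]
\end{lem}

\begin{proof}
Given a prime $\ell$, put $f_i(q)=f(\ell^iq)$ if $\ell\nmid q$, and $f_i(q)=0$ otherwise. Define $g_j$ in the same way. Then
\begin{equation}\label{slice}
\Lambda_\Phi(f,g)=\sum_{i,j\ge0}\Lambda_{\Phi^{(j-i)}}(f_i,g_j),\qquad \cM(\Phi^{(m)})\le\ell^{-\sigma|m|}\cM(\Phi),
\end{equation}
where $\Phi^{(m)}=\Phi_{\ell^m,1}$ for $m\ge0$ and $\Phi^{(m)}=\Phi_{1,\ell^{-m}}$ for $m<0$.

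Let $\mathcal P$ be the set of primes that divide an element of $\supp f\cup\supp g$, and let $\ell_0=\ell_0(p,\sigma)$ be large. We first assume that all primes in $\mathcal P$ exceed $\ell_0$. In this case we prove the bound with constant $2$, for all $\Phi$ simultaneously, by induction on $|\mathcal P|$. If $\mathcal P$ is empty, it follows from $\Phi(1,1)\le\|\Phi\|_*$.

For the induction step, normalize $\|f\|_p=\|g\|_p=\cM(\Phi)=1$, and suppose that $\Lambda:=\Lambda_\Phi(f,g)>2$. Let $\mu$ be the probability measure which gives $(q,r)$ the mass $f(q)g(r)\Phi(a,b)/\Lambda$. Fix $\ell\in\mathcal P$ and put $x_i=\|f_i\|_p$, $y_j=\|g_j\|_p$. By \eqref{slice} and the induction hypothesis,
\[
\mu\big(v_\ell(q)=i,\ v_\ell(r)=j\big)\le\ell^{-\sigma|i-j|}x_iy_j.
\]
Let $n_\ell$ and $\xi$ be given by Lemma \ref{local}. Summing over $i,j$ gives
\[
1\le1-(1-p/2)\xi+O(\ell^{-\sigma}\xi^{1/p}),
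\]
so $\xi\ll\ell^{-\sigma p'}$. The third bound of Lemma \ref{local} now yields
\[
\mu\big(v_\ell(q)\ne n_\ell\text{ and }v_\ell(r)\ne n_\ell\big)\ll\xi^{2/p}\ll\ell^{-2\sigma/(p-1)}.
\]
Since $2\sigma/(p-1)>1$, these events have total probability at most $1/2$ if $\ell_0$ is large enough.

Put $N=\prod_{\ell\in\mathcal P}\ell^{n_\ell}$, and write $q/N=s/t$ and $r/N=s'/t'$ in lowest terms. Outside the events above we have $\gcd(st,s't')=1$, so $a=s't$ and $b=st'$. Take $F(s,t)=f(Ns/t)$ and $G(s',t')=g(Ns'/t')$ on coprime pairs for which the argument is an integer, and zero elsewhere. Then $\|F\|_p=\|G\|_p=1$, and we obtain $\Lambda/2\le\|\Phi\|_*\le1$. This contradiction completes the induction.

Finally we admit the primes $\ell\le\ell_0$ one at a time. By \eqref{slice} and the inequality $\sum_ix_iy_{i+m}\le\|x\|_p\|y\|_p$, each of them multiplies the constant by at most $\sum_{m\in\Z}\ell^{-\sigma|m|}$.
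\end{proof}

\begin{lem}\label{twist}
Suppose $\kappa(\gamma)<\infty$ and let $C>0$. Let $S,S'\subset\N$ be finite, let $U,V\ge1$, and put $H=\max\{U,V\}$. If $(\log3H)^{-C}\le\eta\le1$, then
\[
\#\{(q,r)\in S\times S':a\le U,\ b\le V,\ \|(a-b)\gamma\|\le\eta\}\ll_{\gamma,p,C}(|S||S'|)^{1/p}(\eta UV)^{1/p'}.
\]
\end{lem}

\begin{proof}
By symmetry we may assume $H=U$. Let $\Phi$ be the indicator function of the three conditions on $(a,b)\in\N^2$. Choose $\sigma$ with $(p-1)/2<\sigma<1/p'$, and put $\sigma_0=1/p'-\sigma$. By Lemma \ref{transfer}, it suffices to prove that
\begin{equation}\label{goal}
(uv)^\sigma\|\Phi_{u,v}\|_*\ll(\eta UV)^{1/p'}\qquad(u,v\in\N).
\end{equation}

Split $s,t,s',t'$ into dyadic ranges whose left endpoints $s_0,t_0,s_0',t_0'$ are powers of two. Group the resulting boxes according to
\[
U_1=s_0't_0\le U/u,\qquad V_1=s_0t_0'\le V/v.
\]
Let $R(U_1,V_1)$ be the largest number of points with $\Phi_{u,v}(s't,st')=1$ in one box of the group. Within a group, $(s_0,t_0)$ and $(s_0',t_0')$ determine each other. Apply H\"older's inequality in each box, and then $\sum x_iy_i\le\|x\|_p\|y\|_p$ across the boxes of a group. This gives
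\begin{equation}\label{boxes}
\|\Phi_{u,v}\|_*\le\sum_{U_1,V_1}R(U_1,V_1)^{1/p'}.
\end{equation}
The trivial bound $R(U_1,V_1)\le U_1V_1$ shows that the left side of \eqref{goal} is $O((uv)^{-\sigma_0}(UV)^{1/p'})$. This suffices if $U$ is bounded or if $u>\eta^{-1/\sigma_0}$. So assume that $U$ is large and that $u\le\eta^{-1/\sigma_0}\le(\log3U)^{C/\sigma_0}$.

We claim that
\begin{equation}\label{Rbound}
R(U_1,V_1)\ll\eta U_1V_1\qquad\text{whenever }U_1>U^{1/2}.
\end{equation}
Since $U^{1/2}\le\eta U/u$, this and the trivial bound for smaller $U_1$ make \eqref{boxes} at most $O((\eta UV/uv)^{1/p'})$, which proves \eqref{goal}.

To prove \eqref{Rbound}, fix $s$ and $t'$. Majorizing by a Fej\'er kernel, the number of pairs $s',t$ in their ranges with $\|(us't-vst')\gamma\|\le\eta$ is
\[
\ll\eta U_1+\eta\sum_{1\le\nu\le1/\eta}\Big|\sum_{s',t}e(\nu u\gamma s't)\Big|.
\]
Let $M_1\le M_2$ be the lengths of the two ranges, so that $M_1M_2=U_1$ and $M_2>U^{1/4}$. Call an integer $m\ge0$ bad if $\|\nu um\gamma\|\le U^{-1/8}$. Since $\kappa(\gamma)<\infty$, every $n\in\N$ with $\|n\gamma\|\le2U^{-1/8}$ satisfies $\log n\gg(\log\log U)^2$. On the other hand, $\nu u/\eta$ is bounded by a fixed power of $\log U$. Hence distinct bad integers differ by more than $1/\eta$. As $0$ is bad, the shorter range contains at most $2\eta M_1$ bad integers. For every other value of the shorter variable, the geometric sum over the longer one is at most $U^{1/8}\le\eta M_2$ in absolute value. So each exponential sum is $O(\eta U_1)$, and \eqref{Rbound} follows.
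\end{proof}

\subsection*{Overlap estimates for non-resonant pairs}

We use two standard facts; compare \cite{Hau,Sch}. The first is
\begin{equation}\label{overlap}
\lambda(A_q\cap A_r)\le\lambda(A_q)\lambda(A_r)+2\psi(r)/a.
\end{equation}
To see this, put $\beta=\gcd(q,r)\alpha$. Given $a\beta=r\alpha\in\T$, the point $b\beta=q\alpha$ is uniformly distributed on $a$ equally spaced points. At most $2a\psi(q)+1$ of these lie within $\psi(q)$ of $\gamma$.

Secondly, if $\alpha\in\R$ and $n,n'\in\Z$ satisfy $|q\alpha-n-\gamma|\le\psi(q)$ and $|r\alpha-n'-\gamma|\le\psi(r)$, then eliminating $\alpha$ gives
\begin{equation}\label{meet}
|(a-b)\gamma-(bn'-an)|\le a\psi(q)+b\psi(r).
\end{equation}

Fix $0<c\le1/2$ and $B_0\ge5$. Let $\cB$ be the set of integers $B\ge B_0$ such that $\|B\gamma\|\le2B^{-1/c}$ and the integer $h=h(B)$ nearest to $B\gamma$ is coprime to $B$. For $B\in\cB$, call a pair $q\ne r$ \emph{$B$-resonant} if
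\begin{itemize}
\item[(R1)] $a\equiv b\pmod B$ and $a,b\le\|B\gamma\|^{-1}$;
\item[(R2)] $\psi(q),\psi(r)\ge\|B\gamma\|^4$;
\item[(R3)] $I_{q,n}\cap I_{r,n'}\ne\emptyset$ implies $b\mid Bn+h$ and $a\mid Bn'+h$.
\end{itemize}
This notion is symmetric in $q$ and $r$. A pair $q\neq r$ is \emph{non-resonant} if it is not $B$-resonant for any $B\in\cB$.

\begin{proposition}\label{nonres}
Let $\kappa(\gamma)<\infty$, let $\psi$ be $K$-regular, and let $0<\varepsilon\le c/20$. For every finite $S\subset\supp\psi$,
\[
\sum_{\substack{(q,r)\in S^2\\ \text{non-resonant}}}\lambda(A_q\cap A_r)\le\Psi_S^2+O_{\gamma,K,c,B_0,\varepsilon}\big(\Psi_S^{1+\varepsilon}\big).
\]
\end{proposition}

\begin{proof}
Define $p$ by $2/p=1+\varepsilon$, so that $2/p'=1-\varepsilon$ and $1/p'\ge2/5$. Choose $0<D_0\le2^{-8}$ such that $\|n\gamma\|>2D_0$ for $1\le n<B_0$. Put
\[
S_{k,i}=\{q\in S:2^{-k-1}<\psi(q)/q\le2^{-k},\ 2^{-i-1}<\psi(q)\le2^{-i}\},\qquad m_{k,i}=2^{-i}|S_{k,i}|.
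\]
Then $\sum m_{k,i}\le\Psi_S$. By regularity, for each $k$ at most $2K$ of the sets $S_{k,i}$ are non-empty.

By symmetry it is enough to treat pairs of distinct $q\in S_{k,i}$ and $r\in S_{l,j}$ with $k\le l$. Put $\rho=2^{k-l}$. Divide these pairs into \emph{cells} according to the number $D\in2^{\Z}$ with $D/2<2^{-k}\lcm(q,r)\le D$. Since $\lcm(q,r)=aq=br$, every pair in a cell satisfies
\[
D/4<a\psi(q)\le D,\qquad b\psi(r)\le\rho D,\qquad a\le U:=2^{i+1}D,\qquad b\le V:=2^{j+1}\rho D.
\]
Consider a non-empty cell and put $H=\max\{U,V\}$. Let $E$ be the number of its pairs with $\|(a-b)\gamma\|\le2D$. By \eqref{meet}, all its other pairs have $A_q\cap A_r=\emptyset$. Suppose we know that
\begin{equation}\label{gain}
E\ll(|S_{k,i}||S_{l,j}|)^{1/p}(\Gamma UV)^{1/p'}
\end{equation}
for some $\Gamma>0$. By \eqref{overlap}, the positive parts of $\lambda(A_q\cap A_r)-\lambda(A_q)\lambda(A_r)$ then sum over the cell to
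\begin{equation}\label{cell}
\ll2^{-i-j}D^{-1}E\ll(m_{k,i}m_{l,j})^{1/p}D^{-\varepsilon}(\rho\Gamma)^{1/p'}.
\end{equation}
Let $M=\#\{1\le n\le H:\|n\gamma\|\le2D\}$, and let $C=C(c,\varepsilon)$ be large. We distinguish four cases, in each of which the earlier ones are excluded.

\smallskip
\emph{Case 1: $D\ge D_0$ or $\rho\le D$.} Lemma \ref{twist} with $\eta=1$ gives \eqref{gain} with $\Gamma=1$.

\smallskip
\emph{Case 2: $D\ge(\log3H)^{-C}$.} Lemma \ref{twist} with $\eta=2D$ gives \eqref{gain} with $\Gamma=D$.

\smallskip
\emph{Case 3: $M\le D^cH$.} Let $\mathcal R$ be the set of $(a,b)\in\N^2$ with $a\ne b$, $a\le U$, $b\le V$ and $\|(a-b)\gamma\|\le2D$. Then $|\mathcal R|\le2M\min\{U,V\}\le2D^cUV$. By Cauchy--Schwarz and the standard bounds for moments of $\tau$,
\[
\sum_{(a,b)\in\mathcal R}\tau(ab)^{C_p}\ll D^{c/2}UV(\log3H)^{O_p(1)}\ll D^{c/4}UV,
\]
provided $C$ is large enough. Lemma \ref{tensor} gives \eqref{gain} with $\Gamma=D^{c/4}$.

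\smallskip
In each of these three cases, \eqref{cell} is
\[
\ll(m_{k,i}m_{l,j})^{1/p}\min\{D,1/D\}^\varepsilon\rho^{1/5}.
\]
The sum over $D$ converges. We have $(mm')^{1/p}\le m^{1+\varepsilon}+(m')^{1+\varepsilon}$, and there are at most $2K$ classes for each $k$. Hence all these cells together contribute $O(\sum m_{k,i}^{1+\varepsilon})=O(\Psi_S^{1+\varepsilon})$.

\smallskip
\emph{Case 4: the remaining cells.} Here $D<D_0$, $\rho>D$ and $M>D^cH\ge16DH$. We finish the proof by showing that every pair of such a cell with $A_q\cap A_r\ne\emptyset$ is resonant.

The parallelogram $\{(x,y):|x|\le H,\ |x\gamma-y|\le2D\}$ has area $8DH$ and contains exactly $2M+1$ integer points. If these were not collinear, Pick's formula would give their convex hull an area of at least $M-1/2\ge M/2>8DH$, which is impossible. So they are the points $\nu(B,h)$, $|\nu|\le M$, for some primitive vector $(B,h)$ with $B\ge1$. It follows that
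\[
B\le H/M<D^{-c},\qquad \|B\gamma\|=|B\gamma-h|\le2D/M\le\min\{2D,1/H\}.
\]
By the choice of $D_0$ we have $B\ge B_0$, and so $B\in\cB$.

Suppose $I_{q,n}\cap I_{r,n'}\ne\emptyset$. For suitable representatives $n,n'$, inequality \eqref{meet} places $(a-b,\,bn'-an)$ in the parallelogram, so this point is a multiple of $(B,h)$. Therefore
\[
B\mid a-b\qquad\text{and}\qquad a(Bn+h)=b(Bn'+h).
\]
Since $\gcd(a,b)=1$ and $a,b\le H\le\|B\gamma\|^{-1}$, we obtain (R1) and (R3). Finally, $\psi(q)>D/U$ and $\psi(r)>\rho D/V$. Both exceed $D^2/H\ge\|B\gamma\|^3/4\ge\|B\gamma\|^4$, which is (R2).
\end{proof}

\subsection*{Overlap estimates for resonant pairs}

For resonant pairs we first discard a small proportion of the arcs. The next lemma specifies which arcs to keep, and bounds the overlaps that survive.

\begin{lem}\label{typical}
Let $0<\delta\le1/4$, let $L\ge L_0(\delta)$, and put $X=\exp(e^L)$. Let $S\subset\N$ satisfy $|S|\le X^5$. Then there are sets $\mathcal T_q\subset\N$ $(q\in S)$, each closed under taking divisors, such that the following hold for every $q\in S$ and $B\in\N$.
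\begin{itemize}
\item[(i)] If $\gcd(h,B)=1$, the proportion of $n\bmod q$ with $\gcd(Bn+h,q)\notin\mathcal T_q$ is at most $\exp(-L^{1/4})$.
\item[(ii)] Let $S(q,B)$ be the set of $r\in S\setminus\{q\}$ such that $a,b\le X$, $a\in\mathcal T_r$, $b\in\mathcal T_q$, $a\equiv b\pmod B$, and the largest prime factor of $ab$ divides $b$. Then
\[
\sum_{r\in S(q,B)}\frac1b\le\begin{cases}e^{L^2}&\text{always},\\ e^{-L}&\text{if }\log B\ge(\frac12+2\delta)L^2.\end{cases}
\]
\end{itemize}
\end{lem}

\begin{proof}
Put $Y_1=e^{4L}$ and $Y_2=e^{L^2}$. For $m\in\N$ let $S_\ell(m)$ be the set of elements of $S$ which have the same valuation as $m$ at every prime below $\ell$. For $q\in S$ let $\pi_\ell(q)$ be the proportion of $s\in S_\ell(q)$ with $v_\ell(s)=v_\ell(q)$. The product $\prod_\ell\pi_\ell(q)$ telescopes to $1/|S|$, so
\[
\sum_\ell(1-\pi_\ell(q))\le\log|S|\le5e^L.
\]
Call $\ell$ \emph{uncertain for $q$} if $Y_1<\ell\le X$ and $\pi_\ell(q)<1-\ell^{-1/2}$. Then
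\begin{equation}\label{uncertain}
\sum_{\ell\text{ uncertain for }q}\frac1\ell\le5e^LY_1^{-1/2}=5e^{-L}.
\end{equation}
Write
\[
\Omega(d;y)=\sum_{\ell\le y}v_\ell(d),\qquad F(d)=\sum_{\ell\mid d,\ \ell\le X}(L-\log\log\ell).
\]
Let $\mathcal T_q$ consist of those $d$ which have no prime factor uncertain for $q$ and which satisfy
\begin{equation}\label{anatomy}
\Omega(d;X)\le L^{4/3},\qquad\Omega(d;Y_2)\le L^{1/3},\qquad F(d)\le(\tfrac12+\delta)L^2.
\end{equation}
All these conditions pass to divisors.

\smallskip
\emph{Proof of (i).} Let $d=\gcd(Bn+h,q)$ with $n$ uniform modulo $q$. By the Chinese Remainder Theorem the $v_\ell(d)$ are independent, and $\mathbb P(\ell^j\mid d)\le\ell^{-j}$. Mertens' estimate gives $\mathbb E\,(3/2)^{\Omega(d;y)}\ll(\log y)^{3/2}$. So the first two conditions in \eqref{anatomy} fail with probability
\[
\ll e^{3L/2}(2/3)^{L^{4/3}}+L^3(2/3)^{L^{1/3}}.
\]
For the third, take $t=\delta/(L+1)$ and use $e^x-1\le(1+\delta)x$ for $0\le x\le\delta$. Then
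\[
\log\mathbb E\,e^{tF(d)}\le(1+\delta)t\sum_{\ell\le X}\frac{L-\log\log\ell}{\ell}=(1+\delta)\frac{tL^2}2+O(1).
\]
So the third condition fails with probability $O(e^{-\delta^2L/2})$. Together with \eqref{uncertain}, this proves (i).

\smallskip
\emph{Proof of (ii).} Fix $q$ and $B$. Encode $r\in S(q,B)$ by the word $(\ell_1,j_1)\cdots(\ell_k,j_k)$, where $\ell_1<\dots<\ell_k$ are the primes dividing $ab$ and $j_i=v_{\ell_i}(r/q)$. The word determines $r$, and we have $1\le k\le2L^{4/3}$ and $j_k<0$. Give a letter the weight
\[
w(\ell,j)=\begin{cases}\ell^{\,j}&\text{if }j<0,\\ 2^{-j}/Y_1&\text{if }j>0,\ \ell\le Y_1,\\ 2^{-j}\log\ell/\log X&\text{if }j>0,\ \ell>Y_1.\end{cases}
\]
Let $w(r)$ be the product of the weights of the letters of $r$. The letters with $j<0$ contribute exactly $1/b$. Since $a$ satisfies \eqref{anatomy}, we get
\begin{equation}\label{weight}
1/b\le w(r)\exp\big(F(a)+5L^{4/3}\big).
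\end{equation}

Fix a prefix, possibly empty. We claim that \emph{the letters which immediately follow this prefix in at least one of our words have total weight at most $2L$}. Those with $j<0$ have total weight at most $\sum_{\ell\le X}1/(\ell-1)=L+O(1)$. Those with $j>0$ and $\ell\le Y_1$ have total weight at most $1$.

Let $\ell^{(1)}<\dots<\ell^{(m)}$ be the primes occurring in the remaining letters. Let $q'=q\prod\ell_i^{j_i}$, where the product runs over the prefix. Suppose that $\ell=\ell^{(\nu)}$ follows the prefix, with positive exponent, in the word of $r$. Then $r$ and $q'$ agree at all primes below $\ell$ and differ at $\ell$. In particular $S_\ell(q')=S_\ell(r)$ is non-empty. Moreover $\ell\mid a$ and $a\in\mathcal T_r$, so $\ell$ is not uncertain for $r$. Hence at most a proportion $\ell^{-1/2}$ of $S_\ell(q')$ agrees with $q'$ at $\ell$. The sets $S_\ell(q')$ are nested, and therefore
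\[
1\le|S_{\ell^{(m)}}(q')|\le X^5\prod_{\nu<m}(\ell^{(\nu)})^{-1/2}.
\]
It follows that $\sum_{\nu\le m}\log\ell^{(\nu)}\le11\log X$. The remaining letters thus have total weight at most $11$, which proves the claim.

The congruence gives a better bound for the last letter. The first $k-1$ letters determine $a$ and $b'=b/n$, where $n=\ell_k^{-j_k}\le X$. Since $a\equiv b\pmod B$ and $\gcd(a,b)=1$, we have $\gcd(b,B)=1$. So $b'n\equiv a\pmod B$ confines $n$ to one residue class. The possible last letters with $\ell_k\ge y$ therefore have total weight at most $1/y+(1+\log X)/B$. Applying the claim to the earlier letters and summing over $k$, we obtain
\begin{equation}\label{words}
\sum_{r\in S(q,B):\ \ell_k\ge y}w(r)\le e^{O(L^{4/3}\log L)}\Big(\frac1y+\frac1B\Big)\qquad(y\ge1).
\end{equation}

For words with $\ell_k>Y_2$, we use \eqref{words} with $y=Y_2$, together with $F(a)\le(\frac12+\delta)L^2$. If $\ell_k\le Y_2$, then $a$ and $b$ each have at most $L^{1/3}$ prime factors, counted with multiplicity, so $F(a)\ll L^{4/3}$. Also $\max\{a,b\}>B$, because $a$ and $b$ are distinct and congruent. For these words we may therefore take $y=B^{L^{-1/3}}$. By \eqref{weight},
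\[
\sum_{r\in S(q,B)}\frac1b\le e^{O(L^{4/3}\log L)}\Big(e^{(1/2+\delta)L^2}\big(e^{-L^2}+B^{-1}\big)+B^{-L^{-1/3}}\Big).
\]
This is at most $e^{L^2}$ for large $L$. If $\log B\ge(\frac12+2\delta)L^2$, the large bracket is at most $e^{-L^2/4}+e^{-\delta L^2}+e^{-L^{5/3}/2}$, and the second bound follows.
\end{proof}

\subsection*{Finishing the proof of Lemma \ref{key}}

If $\gamma$ is a non-Liouville irrational, we can choose $c$ so small and $B_0$ so large that $\cB$ is empty. Then every pair $q\ne r$ is non-resonant. Part (ii) follows from Proposition \ref{nonres} on adding the diagonal contribution $\Psi_S$.

For part (i), write $\Psi=\Psi_S$, which we may assume to be large. Choose $0<\delta\le1/4$ with $(\frac12+2\delta)\kappa(\gamma)<1$, and define $L_B>0$ by
\[
\log B=(\tfrac12+2\delta)L_B^2.
\]
Take $c=1/2$, and take $B_0\ge5$ so large that $\|B\gamma\|^{-1}\le\exp(e^{L_B})$ for all $B\ge B_0$. For $B\in\cB$ we have $|\gamma-h/B|<1/(2B^2)$, so $h/B$ is a convergent of $\gamma$ by Legendre's criterion. Denominators of convergents grow at least exponentially. Hence the $n$-th element of $\cB$ has $L_B\gg\sqrt n$.

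Put $L_*=\frac12\sqrt{\log\Psi}$. For each $B\in\cB$ we apply Lemma \ref{typical} with $L=\max\{L_B,L_*\}$ to the set
\[
S^B=\{q\in S:\psi(q)\ge\|B\gamma\|^4\}.
\]
This is allowed because $X\ge\max\{\Psi,\|B\gamma\|^{-1}\}$, so that $|S^B|\le X^5$. Denote the resulting sets by $\mathcal T_q^B$. Let $A_q'$ be the union of those arcs $I_{q,n}$ for which
\[
\gcd(Bn+h(B),q)\in\mathcal T_q^B\qquad\text{for all }B\in\cB\text{ with }q\in S^B.
\]
By Lemma \ref{typical}(i) we have $\lambda(A_q\setminus A_q')\le\vartheta\lambda(A_q)$, where
\[
\vartheta=\sum_{B\in\cB}\exp\big(-\max\{L_B,L_*\}^{1/4}\big)\ll\exp\big(-\tfrac12L_*^{1/4}\big)\ll(\log\Psi)^{-8}.
\]

Consider a $B$-resonant pair with $A_q'\cap A_r'\ne\emptyset$. Order it so that the largest prime factor of $ab$ divides $b$. By (R2), both $q$ and $r$ lie in $S^B$. By (R3) and closure under divisors, $b\in\mathcal T_q^B$ and $a\in\mathcal T_r^B$. Together with (R1), this shows that $r\in S^B(q,B)$. Only a proportion $1/b$ of the $n\bmod q$ satisfy $b\mid Bn+h$, so (R3) also gives $\lambda(A_q'\cap A_r')\le\lambda(A_q)/b$. Lemma \ref{typical}(ii) now yields
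\[
\sum_{\substack{(q,r)\in S^2\\ \text{resonant}}}\lambda(A_q'\cap A_r')\le2\Psi\Big(\sum_{\substack{B\in\cB\\ L_B<L_*}}e^{L_*^2}+\sum_{\substack{B\in\cB\\ L_B\ge L_*}}e^{-L_B}\Big)\ll\Psi^{5/4}\log\Psi.
\]

Let $\cN'=\sum_{q\in S}\mathbf 1_{A_q'}$. The last estimate and Proposition \ref{nonres} give $\int(\cN')^2\le\Psi^2+O(\Psi^{3/2})$. Also $\int\cN'\ge(1-\vartheta)\Psi$, and so
\[
\int(\cN'-\Psi)^2\,d\lambda\le2\vartheta\Psi^2+O(\Psi^{3/2})\ll\Psi^2(\log\Psi)^{-8}.
\]
Since $\int|\cN_S-\cN'|\le\vartheta\Psi$, part (i) follows by Cauchy--Schwarz. \qed

\section{Proof of Lemma \ref{block}}\label{sec4}

As in \cite{DS}, we use denominators $P/t$ with $P$ a product of many primes. Splitting numerators by their number of prime factors is also a feature of the counterexamples in \cite{HMP}. To reach the constant $2$, we let $t$ have far more prime factors than a typical integer, with their number decreasing geometrically from one scale to the next.

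Since $\kappa(\gamma)>2$, there are a fixed $0<\delta<1/2$ and arbitrarily large $L$ for which some reduced fraction $h/B$ satisfies
\[
|\gamma-h/B|\le\psi_0:=\exp(-e^L),\qquad\log B\le(\tfrac12-\delta)L^2.
\]
All asymptotic notation below refers to $L\to\infty$. Put
\[
w=L^{2/3},\qquad J=\lfloor L/w\rfloor-1,\qquad m=\lfloor(1-\delta)w\rfloor.
\]
For $2\le j\le J$, let $\mathcal P_j$ be the set of primes with $(j-1)w<\log\log\ell\le jw$, and let $k_j=\lceil e^{(J-j)w}\rceil$. All these primes exceed both $B$ and $e^L\ge k_j$, and $\sum_{\ell\in\mathcal P_j}1/\ell=w+O(1)$. In particular $|\mathcal P_j|\ge k_j$.

Let $T^*$ be the set of products of exactly $k_j$ distinct primes from each $\mathcal P_j$. Every $t\in T^*$ has $\log t\le2Je^{Jw}\le e^L$, so $T^*\subset[1,1/\psi_0]$. Hence there is a dyadic piece $T=T^*\cap[T_0,2T_0)$ with
\begin{equation}\label{popular}
\sum_{t\in T^*}\frac1t\le2e^L\,\frac{|T|}{T_0}.
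\end{equation}

We claim that the periodic set $Y=\{tz:t\in T,\ z\in\Z,\ z\equiv h\bmod B\}$ has density
\begin{equation}\label{density}
\mathrm d(Y)=o\big(|T|/(BT_0)\big).
\end{equation}
Fix $t\in T$. As $z$ runs over its residue class, the number of primes $\ell\in\mathcal P_j$ with $\ell\mid z$ and $\ell\nmid t$ is a sum of independent Bernoulli variables with mean $w+O(1)$. By Chebyshev's inequality, the proportion of $z$ for which this number is below $m$ for some $j$ is $O(J/w)=o(1)$. Summing over $t$, the corresponding products $tz$ have density $o(|T|/(BT_0))$.

Every other element of $Y$ has at least $k_j+m$ prime factors in each $\mathcal P_j$. So it has at least $\Pi:=\prod_j\binom{k_j+m}{m}$ divisors in $T^*$, where
\[
\log\Pi\ge\sum_{j=2}^Jm\big((J-j)w-\log m\big)=\big(\tfrac12-\tfrac\delta2+o(1)\big)L^2.
\]
The mean number of divisors of an integer in $T^*$ is $\sum_{t\in T^*}1/t$. By Markov's inequality and \eqref{popular}, these elements have density at most $2e^L|T|/(T_0\Pi)$. Since $e^LB=o(\Pi)$, this proves \eqref{density}.

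For $c\bmod B$, let $T(c)=\{t\in T:t\equiv c\bmod B\}$, and define $Y(c)$ like $Y$ with $T(c)$ in place of $T$. The set $Y(c)$ lies in the class $ch\bmod B$. As $\gcd(h,B)=1$, these sets partition $Y$. By \eqref{density}, some non-empty $T(c)$ therefore satisfies $\mathrm d(Y(c))=o(|T(c)|/(BT_0))$.

Let $P$ be the product of all primes in the sets $\mathcal P_j$, and put $S_0=\{P/t:t\in T(c)\}$. If $q=P/t\in S_0$ and $|q\alpha-n-\gamma|\le\psi_0$, then
\[
|BP\alpha-t(Bn+h)|\le2Bt\psi_0\le4BT_0\psi_0.
\]
Since $Y(c)$ has period $BP$, it follows that
\[
\lambda\Big(\bigcup_{q\in S_0}\{\alpha:\|q\alpha-\gamma\|\le\psi_0\}\Big)\le8BT_0\psi_0\,\mathrm d(Y(c))=o(\psi_0|S_0|).
\]
Finally, $\psi_0|S_0|\le1$. Let $S$ be the union of $\lceil1/(\psi_0|S_0|)\rceil$ pairwise disjoint integer dilates of $S_0$. Then $\psi_0|S|\ge1$, and the union of the sets attached to $S$ has measure $o(1)$. \qed

\subsection*{Further remarks}

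\emph{Hausdorff measures.} Let $\kappa(\gamma)<2$, let $\psi$ be $K$-regular, and let $0<s<1$. Then
\[
\mathcal H^s(W(\psi,\gamma))=\begin{cases}0&\text{if }\sum q^{1-s}\psi(q)^s<\infty,\\ \infty&\text{if }\sum q^{1-s}\psi(q)^s=\infty.\end{cases}
\]
The convergence case follows by covering with the arcs $I_{q,n}$. For divergence we use the Mass Transference Principle \cite{BV}: if $r_i\to0$ and $\limsup B(x_i,r_i^s)$ has full Lebesgue measure, then $\limsup B(x_i,r_i)$ has infinite $\mathcal H^s$-measure. The enlarged arcs belong to the function $\psi_s(q)=q(\psi(q)/q)^s$. If $\psi_s(q)>1/2$ infinitely often, their limsup is $\T$. Otherwise we discard finitely many $q$. Each level set of $\psi_s$ is covered by $O_s(1)$ level sets of $\psi$, so $\psi_s$ is regular and Theorem \ref{thm2} applies.

\smallskip
\emph{Linear forms.} Let $\gamma$ be a non-Liouville irrational, let $\mathcal Q\subset\Z^n\setminus\{0\}$ be arbitrary, and let $\psi:\N\to[0,1/2]$ be non-increasing. Write $|\mathbf q|$ for the maximum norm, and suppose that $\Psi(Q):=2\sum_{\mathbf q\in\mathcal Q,\,|\mathbf q|\le Q}\psi(|\mathbf q|)\to\infty$. Then for almost every $\boldsymbol\alpha\in\T^n$,
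\[
\#\{\mathbf q\in\mathcal Q:|\mathbf q|\le Q,\ \|\mathbf q\cdot\boldsymbol\alpha-\gamma\|\le\psi(|\mathbf q|)\}=\Psi(Q)+O\big(\Psi(Q)^{1/2+\varepsilon}\big).
\]
Indeed, Lemma \ref{key}(ii) applies, with a uniform constant, to the positive multiples of each primitive vector. Each line carries two such rays, and the events attached to non-parallel vectors are pairwise independent \cite[Chapter 1, Lemma 9]{Spr}. So the variance bound holds for every finite subset of $\mathcal Q$. Now list $\mathcal Q$ by increasing norm and repeat the proof of Theorem \ref{thm2}(ii).

\smallskip
\emph{The exponent $\theta=1$.} The following construction is essentially that of Ram\'irez \cite{Ram}. Let $\gamma$ be arbitrary and let $k\ge1$. The integers $t\geq1$ with $\|t\gamma\|\le2^{-k}$ have positive lower density, so some finite set $T_k$ of them has $\sum_{t\in T_k}1/t\ge2^k$. Let $P_k$ be a common multiple of $T_k$, and put $\psi(P_k/t)=2^{-k}/t$ for $t\in T_k$. If the $P_k$ grow quickly, these blocks are disjoint and $\psi(q)/q$ is non-increasing on its support. Each block contributes at least $1$ to $\sum\psi(q)$. However, every $A_q$ in the $k$-th block lies in $\{\alpha:\|P_k\alpha\|\le2^{1-k}\}$, so $W(\psi,\gamma)$ is null.

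\end{document}
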